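\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\title{Stability of Wardrop equilibria in dynamical transportation networks with multiple origin-destination pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The long-time behavior of selfish traffic is determined for dynamical transportation networks with arbitrary topology and any number of origin-destination pairs. Demands are constant and strictly within the network capacity, and every driver takes a path that gets her to her destination first. Links are first-in-first-out; they may be point queues or have general increasing delay functions. No separation of time scales is assumed. The main result is a dichotomy: every such dynamic equilibrium either converges to the set of static Wardrop equilibria, or has delays that grow linearly in time. From every initial state there is an equilibrium of the first kind. All equilibria are of the first kind if each link capacity exceeds the total demand, as is the case for polynomial delay functions, or if the drivers share an origin or a destination. The second alternative cannot be removed: there are acyclic networks, loaded to an arbitrarily small fraction of their capacity, in which selfish routing makes queues grow forever. Convergence and boundedness of queues were previously known for single-commodity networks. The analysis combines an entropy inequality with convex duality and a fixed-point argument.
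\end{abstract}

\section{Introduction}
Transportation planning and the theory of selfish routing rest on Wardrop's postulate \cite{Wardrop,Beckmann}: under steady demand, traffic settles in a stationary configuration in which only the shortest paths are used. The postulate is static, whereas vehicles take time to travel and queues take time to form and to clear. A basic question is therefore whether selfish drivers in a network with its own physical dynamics do settle in this way, or whether they can produce persistent oscillations or ever-growing congestion.

Como, Savla, Acemoglu, Dahleh, and Frazzoli \cite{CSADF} addressed this question for an acyclic network with one origin-destination pair. They proved that traffic approaches a neighborhood of the Wardrop equilibrium when path preferences change slowly in comparison with the flows, and they listed multiple pairs and cyclic topologies as directions for further work. Multiple pairs are the rule in applications, and they change the problem substantially. A driver can then be delayed by others who depart later from elsewhere, so that the drivers cannot be ordered in a way that lets one determine their decisions one after the other.

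This paper answers the question for arbitrary networks and arbitrary sets of origin-destination pairs, under the standard behavioral model of dynamic traffic assignment. Each driver chooses a path that minimizes the travel time she will experience. The resulting flows are called \emph{dynamic equilibria}, or Nash flows over time \cite{Friesz,KochSkutella,CCL}. This model differs from the slow perturbed best response of \cite{CSADF}, and it contains no small parameter. Each link is first-in-first-out (FIFO) and is described by a monotone flow-delay curve. Vickrey's point queue \cite{Vickrey} is one special case, and the increasing delay functions of the static theory are another.

Our main result states that a dynamic equilibrium has only two possible fates. Either it converges to the set of Wardrop equilibria, or its largest delay grows linearly in time. In particular, delays can neither oscillate periodically nor drift to infinity at a sublinear rate. A convergent equilibrium exists from every initial state, and for large classes of networks all equilibria converge. Our second result shows that linear growth does occur, in acyclic point-queue networks that start empty and are loaded to an arbitrarily small fraction of their capacity. Hence Wardrop's postulate holds whenever congestion does not explode, but spare capacity alone does not prevent an explosion.

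The proof of convergence uses three ideas. First, we follow the logarithm of the factor by which the time gap between two nearby drivers is stretched. Summed over the users of a link, this quantity is the link's backlog plus a nonnegative entropy production. Summed along a trip, it is the logarithm of the derivative of the arrival time, which in equilibrium does not depend on the path. Comparing the two sums bounds all the entropy produced so far by the current delays. Second, a duality argument shows that a large delay must produce a proportional amount of entropy in the near future. Together, these estimates give the dichotomy. Third, to construct a convergent equilibrium, we let drivers opt out at a very high cost, and use the two estimates to show that nobody ever does.

Two lines of research are closely related. The first couples traffic dynamics with adaptive route choice. The result of \cite{CSADF} was extended to cyclic graphs and feedback tolls by Como and Maggistro \cite{ComoMaggistro}, still with one pair and slow updates. Garjani et al.\ \cite{Garjani} treat parallel paths on a single time scale. The second line studies dynamic equilibria, mostly with point queues. For one pair whose demand is within the min-cut capacity, Cominetti, Correa, and Olver \cite{CCO} proved convergence to a steady state, using the objective of a dual linear program as a potential. Olver, Sering, and Vargas Koch \cite{OSV} removed the capacity condition and covered other single-commodity instances, such as those with a common destination. Graf, Ritter, and Vargas Koch \cite{GRV} recently treated one pair with tolls. For general sets of pairs, equilibria are known to exist \cite{MeunierWagner,CCL} and to be possibly non-unique \cite{Iryo}. We are not aware of earlier results on their long-time behavior, or on the boundedness of their queues.

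The logarithmic functional has two precedents. Bramson \cite{Bramson} used an entropy of this type for FIFO fluid networks with fixed routes, and the potential in \cite{GRV} contains a logarithmic correction that compensates for the time shifts caused by tolls. What is new here is that the equilibrium condition makes an entropy argument work when many commodities change their routes over time. As for the negative result, FIFO networks are known to be unstable at arbitrarily low load when an adversary injects traffic in a cyclic network \cite{BGL}. In our example the network is acyclic, the demand is constant, and every driver behaves optimally.

Section~\ref{sec:model} describes the model and states the two theorems. Section~\ref{sec:proofs} proves the first, and Section~\ref{sec:example} constructs the networks of the second. Section~\ref{sec:conclusion} lists some questions that remain open.

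We use the following notation. The set of nonnegative reals is $\R_+$, the transpose of a matrix $A$ is $A^\top$, and $x\cdot y$ is the scalar product. A prime denotes a derivative. We write $\mathbf 1\{\cdot\}$ for an indicator, $|\cdot|$ for the cardinality of a finite set, and $\dist$ for the Euclidean distance from a point to a set. By convention, $0\log0=0$.

\section{Model formulation and main results}\label{sec:model}
The model has three components: the network, the dynamics on its links, and the drivers' choice of paths. We describe them in this order.

\subsection{Network characteristics}
Let $\mc G=(\mc V,\mc E)$ be a finite directed graph with $n$ nodes. Cycles and parallel links are allowed. Each element $k$ of a finite set $\mc K$ of \emph{pairs} has an origin $o_k$, a destination $d_k\ne o_k$, and a demand $r_k>0$. Put $r:=\sum_kr_k$. Let $\mc P_k\neq\emptyset$ be the set of all simple paths from $o_k$ to $d_k$, let $\mc P$ be the disjoint union of these sets, and let $A\in\{0,1\}^{\mc E\times\mc P}$ be the link-path incidence matrix. Nodes and links that lie on no path in $\mc P$ are discarded. The set of static path flows is
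\[
\mc S:=\Big\{\pi\in\R_+^{\mc P}:\ \sum\nolimits_{p\in\mc P_k}\pi_p=r_k\ \text{ for all }k\in\mc K\Big\}.
\]

\begin{assumption}\label{as:link}
Every link $e$ has a free-flow time $\tau_e>0$ and a continuous nondecreasing function $\kappa_e:[\tau_e,\infty)\to\R_+$ that is positive on $(\tau_e,\infty)$.
\end{assumption}

The value $\kappa_e(c)$ is the largest flow that the link carries with delay $c$. Accordingly, the \emph{capacity} of the link is $C_e:=\sup\kappa_e\in(0,\infty]$, and its \emph{flow-delay curve} is
\[
\Gamma_e:=\{(f,\tau_e):\ 0\le f\le\kappa_e(\tau_e)\}\cup\{(\kappa_e(c),c):\ c>\tau_e\}.
\]

\begin{example}\label{ex:delay}
Let $T_e:[0,C_e)\to(0,\infty)$ be a continuous, strictly increasing, unbounded delay function. With $\tau_e=T_e(0)$ and $\kappa_e=T_e^{-1}$, the curve $\Gamma_e$ is the graph of $T_e$. This covers increasing polynomials, for which $C_e=\infty$, and the delay functions of all finite-capacity links in \cite{CSADF}.
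\end{example}

\begin{example}\label{ex:queue}
If $\kappa_e\equiv C_e$ is constant, the link is a \emph{point queue}: the delay is $\tau_e$ below capacity, and may take any larger value at capacity.
\end{example}

We require the demand to be strictly within the network capacity. For a single pair, this is the min-cut condition of \cite{CSADF}.

\begin{assumption}\label{as:cap}
There is $\bar\pi\in\mc S$ such that $\bar f:=A\bar\pi$ satisfies $\bar f_e<C_e$ for all $e\in\mc E$.
\end{assumption}

\subsection{Traffic dynamics and route choice behavior}
Let $u_e(t)$ be the rate at which drivers enter link $e$ at time $t\ge0$. A driver entering at time $t$ experiences a delay $c_e(t)$ and leaves at time
\[
E_e(t):=t+c_e(t).
\]
The function $Z_e(c):=\int_{\tau_e}^c\kappa_e(y)\de y$ is an increasing bijection from $[\tau_e,\infty)$ to $\R_+$. We call $z_e:=Z_e(c_e)$ the \emph{backlog} of the link. It is locally absolutely continuous and satisfies
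\begin{equation}\label{eq:link}
z_e'=u_e-f_e,\qquad (f_e,c_e)\in\Gamma_e\quad\text{a.e.},\qquad z_e(0)=0.
\end{equation}
Lemma~\ref{lem:link} shows that $E_e$ is nondecreasing and that $f_eE_e'=u_e$. Thus the link is FIFO, and $f_e(t)$ is its outflow rate at time $E_e(t)$. The meaning of \eqref{eq:link} is that a driver's delay and the flow in which she leaves the link lie on the flow-delay curve. In Example~\ref{ex:queue}, this is exactly the model of \cite{Vickrey,KochSkutella,CCO}, and $z_e$ is the queue length. In Example~\ref{ex:delay}, it is the whole-link model of \cite{Carey} with all the weight placed on the outflow.

A \emph{path inflow} is a bounded measurable map $\pi:\R_+\to\R_+^{\mc P}$, where $\pi_p(\theta)$ is the rate of departures on path $p$ at time $\theta$. For $p=(e_1,\dots,e_l)$, a driver departing at time $\theta$ enters link $e_i$ and reaches her destination at the respective times
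\[
a_{pe_i}(\theta):=E_{e_{i-1}}\circ\dots\circ E_{e_1}(\theta),\qquad
\ell_p(\theta):=E_{e_l}\circ\dots\circ E_{e_1}(\theta),
\]
with $a_{pe_1}(\theta)=\theta$. Conservation of mass requires that
\begin{equation}\label{eq:load}
\int_0^\infty\psi(t)u_e(t)\de t=\sum_{p\ni e}\int_0^\infty\psi(a_{pe}(\theta))\pi_p(\theta)\de\theta
\end{equation}
for every link $e$ and every Borel function $\psi\ge0$. By Lemma~\ref{lem:load}, equations \eqref{eq:link} and \eqref{eq:load} determine all flows and delays from $\pi$.

To allow for an arbitrary initial state, we fix a time $t_0\ge0$ and a \emph{history}, that is, a bounded measurable path inflow on $[0,t_0)$. The history need not match the demands, and its drivers need not behave optimally. It can therefore represent any transient disturbance of demands or route choices. If $t_0=0$, the network starts empty.

\begin{definition}[Dynamic equilibrium]
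A dynamic equilibrium is a path inflow $\pi$ that extends the history and is such that, for a.e.\ $\theta\ge t_0$, one has $\pi(\theta)\in\mc S$ and
\[
p\in\mc P_k,\ \ \pi_p(\theta)>0\quad\Longrightarrow\quad \ell_p(\theta)=\min_{\tilde p\in\mc P_k}\ell_{\tilde p}(\theta).
\]
\end{definition}

\subsection{Objective of the paper and main results}
We compare dynamic equilibria with the following static notion. For $c\in\R_+^{\mc E}$, let $\delta_k(c):=\min_{p\in\mc P_k}(A^\top c)_p$.

\begin{definition}[Wardrop equilibrium]
A Wardrop equilibrium is a pair $(\pi,c)\in\mc S\times\R_+^{\mc E}$ such that $((A\pi)_e,c_e)\in\Gamma_e$ for every link $e$, and $(A^\top c)_p=\delta_k(c)$ for every $p\in\mc P_k$ with $\pi_p>0$. The set of Wardrop equilibria is denoted by $\mc W$.
\end{definition}

In Example~\ref{ex:delay}, all Wardrop equilibria have the same link flow $f^W=A\pi$ \cite{Beckmann}. In Example~\ref{ex:queue}, they correspond to the primal-dual optimal solutions of the minimum-cost multicommodity flow problem with costs $\tau_e$ and capacities $C_e$; see \cite{Nesterov}.

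Let $\omega(t):=\max_ec_e(t)$ be the largest link delay. We call a dynamic equilibrium \emph{convergent} if
\begin{equation}\label{eq:conv}
\lim_{S\to\infty}\ \limsup_{t\to\infty}\ \dist\left(\Big(\frac1S\int_t^{t+S}\pi(\theta)\de\theta,\ c(t)\Big),\ \mc W\right)=0,
\end{equation}
and \emph{explosive} if $\liminf_{t\to\infty}\omega(t)/t>0$.

Only the path flows are averaged in \eqref{eq:conv}. This cannot be avoided, since drivers may keep exchanging equivalent paths without affecting any delay. The delay vector $c(t)$ itself approaches the set of Wardrop delay vectors. In Example~\ref{ex:delay}, where $f_e=\kappa_e(c_e)$, convergence therefore implies
\[
\lim_{t\to\infty}f(t)=f^W.
\]

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{as:link} and~\ref{as:cap} hold, and fix any history. Then:
\begin{itemize}
\item[(i)] Every dynamic equilibrium is either convergent or explosive, and not both.
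\item[(ii)] There exists a convergent dynamic equilibrium.
\item[(iii)] Every dynamic equilibrium is convergent if (a) $C_e>r$ for all $e\in\mc E$, or (b) all pairs have the same origin, or all pairs have the same destination.
\end{itemize}
\end{theorem}

For instance, with polynomial delay functions, the link flows of every dynamic equilibrium converge to $f^W$, whatever the topology, the pairs, the demands, and the history. For point queues, case (b) belongs to the single-commodity theory of \cite{CCO,OSV}. We include it because it holds for all flow-delay curves.

The second result shows that (iii) cannot be extended to all networks, however large the spare capacity.

\begin{theorem}\label{thm:explosive}
For every $\eps\in(0,1)$, there is an acyclic network of point queues with $40$ pairs such that some $\bar\pi\in\mc S$ satisfies $(A\bar\pi)_e\le\eps C_e$ for all $e$, and yet there is an explosive dynamic equilibrium starting from the empty network.
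\end{theorem}

\section{Proofs}\label{sec:proofs}
This section proves Theorem~\ref{thm:main}. By Assumption~\ref{as:cap}, we can fix $\sigma>0$ and $\bar c>\max_e\tau_e$ such that
\begin{equation}\label{eq:slack}
\kappa_e(\bar c)\ge\bar f_e+\sigma\qquad\text{for all }e\in\mc E.
\end{equation}
Since $\bar\pi\in\mc S$, we also have the weak duality inequality
\begin{equation}\label{eq:dual}
\sum_kr_k\delta_k(c)\le\bar f\cdot c\qquad\text{for all }c\in\R_+^{\mc E}.
\end{equation}
Let $R\ge r$ be an upper bound on the total departure rate of the history. All path inflows in this section satisfy $\sum_p\pi_p\le R$. Constants may depend on the network, the demands, and the history, but not on the equilibrium.

\subsection{Well-posedness of the traffic dynamics}
The results of this subsection are of a standard kind; compare \cite{MeunierWagner,CCL}. We prove them because we need general flow-delay curves and an infinite time horizon. The first concerns one link, whose index we omit. Write $U(t):=\int_0^tu(s)\de s$.

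\begin{lemma}\label{lem:link}
For every locally bounded measurable $u\ge0$, equation \eqref{eq:link} has a unique solution. The solutions for two inputs satisfy $\sup_{[0,t]}|z-\tilde z|\le2\sup_{[0,t]}|U-\tilde U|$. The map $E$ is nondecreasing and locally absolutely continuous, and $fE'=u$ a.e.
\end{lemma}
\begin{proof}
Put $B(z):=\{\kappa(Z^{-1}(z))\}$ for $z>0$, and $B(0):=(-\infty,\kappa(\tau)]$. This is a maximal monotone graph in $\R$, so the inclusion $z'+B(z)\ni u$, $z(0)=0$, has a locally absolutely continuous solution \cite[Ch.~III]{Brezis}. Set $f:=u-z'$. Almost everywhere on $\{z=0\}$ we have $z'=0$, hence $f=u\ge0$. So \eqref{eq:link} holds.

For two solutions, let $Y:=U-z$, $\tilde Y:=\tilde U-\tilde z$, and $\eps:=\sup_{[0,t]}|U-\tilde U|$. Wherever $Y-\tilde Y>\eps$ in $[0,t]$, we have $z<\tilde z$, and thus $Y'=f\le\kappa(c)\le\kappa(\tilde c)=\tilde Y'$ a.e. Hence $Y-\tilde Y\le\eps$ on $[0,t]$. By symmetry, the estimate and uniqueness follow.

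On the open set $\{c>\tau\}$, the function $c$ is locally Lipschitz and $fc'=z'=u-f$ a.e. There, $E'=u/f\ge0$. On the complement, $E(t)=t+\tau$. If $s<t$ and $c>\tau$ on $[s,t]$, then $E(s)\le E(t)$. Otherwise, let $\hat s$ be the first point of $[s,t]$ with $c=\tau$; then $E(s)\le E(\hat s)=\hat s+\tau\le E(t)$. Thus $E$ is continuous and nondecreasing, and it maps null sets to null sets. It is therefore locally absolutely continuous. Finally, $E'=1$ and $f=u$ a.e.\ on $\{c=\tau\}$.
\end{proof}

\begin{lemma}\label{lem:load}
For every path inflow, the system \eqref{eq:link}--\eqref{eq:load} has a unique solution with locally bounded $u$. There is a constant $b$ such that
\begin{equation}\label{eq:growth}
\omega(t)\le b(1+t)\qquad\text{for all }t\ge0.
\end{equation}
If $\pi^j\to\pi$ weakly$^*$ in $L^\infty$, then the corresponding delays converge locally uniformly.
\end{lemma}
\begin{proof}
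Let $\tau_*:=\min_e\tau_e$. A driver who enters a link by time $(i+1)\tau_*$ has entered all her previous links by time $i\tau_*$. So the right-hand side of \eqref{eq:load}, as a measure on $[0,(i+1)\tau_*]$, is determined by $\pi$ and by $u$ on $[0,i\tau_*]$. This measure has a bounded density. Indeed, the traffic leaving a link $e$ is the image under $E_e$ of $u_e\de t=f_eE_e'\de t$, and the image of $E_e'\de t$ is Lebesgue measure on the range of $E_e$. Up to time $t$, this traffic therefore has density at most $\sup_{[0,t]}\kappa_e(c_e)$. Existence and uniqueness follow from Lemma~\ref{lem:link} by induction on $i$.

Paths are simple, so $z_e(t)\le U_e(t)\le Rt$. As $Z_e$ grows at least linearly, \eqref{eq:growth} follows. In particular, the link inflows are locally bounded uniformly in $\pi$.

Now let $\pi^j\to\pi$. Every subsequence has a further subsequence along which $u^j$ converges weakly$^*$ on bounded intervals to some $u$. Then $U^j\to U$ locally uniformly. By Lemma~\ref{lem:link}, the delays and the maps $a^j_{pe}$ converge locally uniformly to those generated by $u$. Thus \eqref{eq:load} passes to the limit for continuous, compactly supported $\psi$. By uniqueness, $u$ is the solution for $\pi$.
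\end{proof}

By \eqref{eq:growth}, there is a constant $t_1$ such that $\ell_p(t_0)\le t_1$ for all paths and all path inflows. All drivers of the history have arrived by time $t_1$.

For the proof of part (ii), we give the drivers an outside option with travel time $M\in(0,\infty]$. Put
\[
\ell_k(\theta):=\min\Big\{\theta+M,\ \min_{p\in\mc P_k}\ell_p(\theta)\Big\},\qquad
q_k(\theta):=r_k-\sum_{p\in\mc P_k}\pi_p(\theta)\quad(\theta\ge t_0),
\]
and $q_k:=0$ before $t_0$. An \emph{$M$-equilibrium} is a path inflow that extends the history and is such that, for a.e.\ $\theta\ge t_0$, all $k$, and all $p\in\mc P_k$,
\[
q_k(\theta)\ge0,\qquad \pi_p(\theta)>0\Rightarrow\ell_p(\theta)=\ell_k(\theta),\qquad q_k(\theta)>0\Rightarrow\ell_k(\theta)=\theta+M.
\]
For $M=\infty$, this forces $q_k=0$ and is the definition of a dynamic equilibrium. None of our constants will depend on $M$.

\begin{lemma}\label{lem:exist}
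An $M$-equilibrium exists for every finite $M$.
\end{lemma}
\begin{proof}
The path inflows that extend the history and have $q_k\ge0$ for all $k$ form a convex, weakly$^*$ compact, metrizable subset $X$ of $L^\infty$. Given $\pi\in X$, with arrival times $\ell_p$ and $\ell_k$, call $\tilde\pi\in X$ a best reply if
\[
\int_{t_0}^{S}\sum_k\Big(\tilde q_k\,(\theta+M-\ell_k)+\sum_{p\in\mc P_k}\tilde\pi_p\,(\ell_p-\ell_k)\Big)\de\theta=0\qquad\text{for all }S>t_0.
\]
The best replies form a convex set. It is nonempty, because each demand can be assigned at each time to its first optimal option in a fixed order. By Lemma~\ref{lem:load}, each integral is jointly continuous in $(\pi,\tilde\pi)$, so the best-reply correspondence has a closed graph. The Kakutani--Fan--Glicksberg theorem \cite{Glicksberg} gives a fixed point, which is an $M$-equilibrium.
\end{proof}

\subsection{An entropy inequality}
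Fix an $M$-equilibrium. A \emph{driver} is a pair $(p,\theta)$, and ``almost every driver'' refers to the measures $\pi_p(\theta)\de\theta$. Let $v(e)$ be the tail of link $e$. Let $\ell_{kv}(\theta)$ be the earliest time at which node $v$ can be reached along a path leaving $o_k$ at time $\theta$. This function is nondecreasing. Since the maps $E_e$ are nondecreasing and $E_e(t)\ge t$, deleting a cycle from a walk never delays its arrival.

\begin{lemma}\label{lem:chain}
For almost every driver $(p,\theta)$ and every $e\in p$, the map $E_e$ has a finite positive derivative at $a_{pe}(\theta)$. For almost every driver with $\theta\ge t_0$ and $p\in\mc P_k$, one has $a_{pe}(\theta)=\ell_{kv(e)}(\theta)$ for all $e\in p$. Moreover,
\begin{equation}\label{eq:arrived}
\sum_{p\in\mc P_k}\int_{t_0}^{\hat\theta}\pi_p\log\ell_p'\de\theta\le r_k\big(\ell_k(\hat\theta)-\hat\theta\big)\qquad\text{for all }\hat\theta\ge t_0.
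\end{equation}
\end{lemma}
\begin{proof}
Since $f_eE_e'=u_e$ a.e., the times at which $E_e$ has no finite positive derivative form a null set for $u_e\de t$. By \eqref{eq:load}, almost no driver enters $e$ at such a time.

A nondecreasing map $E$ with a positive derivative at $t$ satisfies $E(s)<E(t)$ for all $s<t$. So, for almost every driver, reaching $v(e)$ before $a_{pe}(\theta)$ and then continuing along $p$ would give a strictly earlier arrival. The equilibrium condition excludes this, which proves the second claim.

Two functions that are differentiable at an interior point where one touches the other from above have the same derivative there. Hence, for a.e.\ $\theta\ge t_0$, we have $\ell_p'=\ell_k'$ if $\pi_p>0$, and $\ell_k'=1$ if $q_k>0$. From $\log x\le x-1$ we get
\[
\sum_{p\in\mc P_k}\pi_p\log\ell_p'\le(r_k-q_k)(\ell_k'-1)=r_k(\ell_k'-1).
\]
Integrating, and using that $\ell_k$ is nondecreasing with $\ell_k(t_0)\ge t_0$, gives \eqref{eq:arrived}.
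\end{proof}

Let $\varphi(x):=x\log x-x+1$ for $x\ge0$. This function is nonnegative and vanishes only at $x=1$. Define the \emph{entropy produced} up to time $t$ by
\[
D_e(t):=\int_0^tf_e\,\varphi(E_e')\de s,\qquad D(t):=\sum_eD_e(t).
\]
These functions are nondecreasing. The function $u_e\log E_e'$ is locally integrable, since it lies between $-f_e$ and $u_eE_e'$. As $f_e\varphi(E_e')=u_e\log E_e'-u_e+f_e$, we have
\[
z_e(t)+D_e(t)=\int_0^tu_e\log E_e'\de s.
\]
We now sum over the links and use \eqref{eq:load} to sum over the drivers instead. For any times $(s_v)_{v\in\mc V}$,
\begin{equation}\label{eq:identity}
\sum_e(z_e+D_e)(s_{v(e)})=\sum_p\int_0^\infty\pi_p(\theta)\sum_{e\in p}\mathbf 1\{a_{pe}(\theta)\le s_{v(e)}\}\log E_e'(a_{pe}(\theta))\de\theta.
\end{equation}
If all the indicators of a driver equal one, her inner sum is $\log\ell_p'(\theta)$ by the chain rule. In particular, if all $s_v\ge t_1$, the history contributes to \eqref{eq:identity} the amount
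\begin{equation}\label{eq:history}
\sum_p\int_0^{t_0}\pi_p\log\ell_p'\de\theta\le R\sum_p\int_0^{t_0}\ell_p'\de\theta\le R\,|\mc P|\,t_1=:\alpha.
\end{equation}

The next lemma is the central estimate. It bounds the entropy produced over the whole past in terms of the present delays.

\begin{lemma}\label{lem:entropy}
For every $M$-equilibrium and every $t\ge t_1$,
\[
D(t)+\sum_eZ_e(c_e(t))\le\alpha+r\sum_ec_e(t)+Q(t),\qquad\text{where }Q(t):=\sum_k\int_{t-M}^tq_k\de\theta.
\]
For a dynamic equilibrium, $Q=0$.
\end{lemma}
\begin{proof}
Take $s_v=t$ for all $v$ in \eqref{eq:identity}. The history contributes at most $\alpha$, and drivers with $\theta>t$ contribute nothing. Fix a pair $k$, and let $\theta_k$ be the largest solution of $\ell_k(\theta_k)=t$. Then $\max\{t_0,t-M\}\le\theta_k\le t$.

The drivers of pair $k$ with $t_0\le\theta\le\theta_k$ have arrived by time $t$. By \eqref{eq:arrived}, they contribute at most $r_k(t-\theta_k)$.

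Almost every driver of pair $k$ with $\theta_k<\theta\le t$ is on exactly one link $e$ at time $t$, in the sense that $a_{pe}(\theta)\le t<E_e(a_{pe}(\theta))$. Her inner sum in \eqref{eq:identity} is $\log(E_e\circ a_{pe})'(\theta)$. Put $g_{ke}:=E_e\circ\ell_{kv(e)}$. Then $E_e\circ a_{pe}\ge g_{ke}$ everywhere, with equality at $\theta$ by Lemma~\ref{lem:chain}. So, for almost every such driver, the inner sum is $\log g_{ke}'(\theta)\le g_{ke}'(\theta)-1$, and $\theta$ belongs to the interval
\[
I_{ke}:=\{\theta:\ \ell_{kv(e)}(\theta)\le t<g_{ke}(\theta)\}.
\]
The nondecreasing function $g_{ke}$ maps $I_{ke}$ into $(t,E_e(t)]$, so that $\int_{I_{ke}}g_{ke}'\de\theta\le c_e(t)$. These drivers depart at total rate $r_k-q_k\le r_k$. Their contribution is therefore at most
\[
r_k\sum_ec_e(t)-\int_{\theta_k}^t(r_k-q_k)\de\theta.
\]
When the two contributions are added, the terms $r_k(t-\theta_k)$ cancel. Summing over $k$ proves the lemma.
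\end{proof}

\subsection{Large delays produce entropy}
We first show that delays change slowly when little entropy is produced.

\begin{lemma}\label{lem:slow}
For every $\eps>0$ there is a constant $K_\eps$ such that, for all $t\le s$,
\[
\|c(s)-c(t)\|_\infty\le\eps(1+s-t)+K_\eps\big(D(s)-D(t)\big).
\]
\end{lemma}
\begin{proof}
Since $\varphi$ is continuous, superlinear, and positive away from $1$, there is $K$ such that $|x-1|\le\eps+K\varphi(x)$ for all $x\ge0$. The function $y:=\max\{c_e,\tau_e+\eps\}$ is locally absolutely continuous, and $0\le y-c_e\le\eps$. Almost everywhere, either $y'=0$, or $y'=E_e'-1$ and $f_e\ge\kappa_e(\tau_e+\eps)>0$. Hence $|y'|\le\eps+KD_e'/\kappa_e(\tau_e+\eps)$. Integrate from $t$ to $s$.
\end{proof}

Large delays cannot remain almost constant for long. If they did, drivers would follow almost shortest paths for a fixed delay vector while keeping the slow links saturated, which is incompatible with \eqref{eq:slack} and \eqref{eq:dual}.

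\begin{lemma}\label{lem:large}
There are positive constants $\omega_0$, $N$, and $\gamma$ such that, for every $M$-equilibrium and every $t\ge t_0$,
\[
\omega(t)\ge\omega_0\quad\Longrightarrow\quad D\big(t+N\omega(t)\big)-D(t)\ge\gamma\,\omega(t).
\]
\end{lemma}
\begin{proof}
Let $F:=\sum_e(\bar f_e+\sigma)$. Choose $N>4n+2$ and $\eps\in(0,1)$ such that
\begin{equation}\label{eq:choice}
(4n+2)F/N+2\eps(F+nr)<\sigma.
\end{equation}
Put $\omega_0:=\max\{1,\bar c/\eps\}$ and $\gamma:=\eps/(2K_{\tilde\eps})$, where $\tilde\eps:=\eps/(2N+2)$. Write $c:=c(t)$ and $\omega:=\omega(t)$. Suppose that $\omega\ge\omega_0$ and $D(t+N\omega)-D(t)<\gamma\omega$. Lemma~\ref{lem:slow}, applied with $\tilde\eps$, gives
\begin{equation}\label{eq:frozen}
\|c(s)-c\|_\infty\le\eps\omega\qquad\text{for all }s\in[t,t+N\omega].
\end{equation}
In particular, all delays in this window are at most $2\omega$. Define
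\[
J:=[t,\ t+(N-2n)\omega],\qquad I:=[t+2n\omega,\ t+(N-2n)\omega].
\]
A trip that starts in $J$ along any path $p$ ends within the window, and its duration differs from $(A^\top c)_p$ by at most $n\eps\omega$. So the paths $p\in\mc P_k$ used during $J$ satisfy $(A^\top c)_p\le\delta_k(c)+2n\eps\omega$. By FIFO, a driver who departs before $t$ arrives before $t+2n\omega$. Hence every driver who enters a link during $I$ has departed during $J$. With \eqref{eq:dual}, this gives
\begin{equation}\label{eq:upper}
\sum_ec_e\int_Iu_e\de s\le\sum_p(A^\top c)_p\int_J\pi_p\de\theta\le N\omega\,(\bar f\cdot c+2nr\eps\omega).
\end{equation}

If $c_e\ge2\eps\omega$, then $c_e(s)\ge\bar c$ throughout the window, so $f_e\ge\bar f_e+\sigma$ there. For such a link, \eqref{eq:frozen} yields
\[
\int_Iu_e\de s=\int_If_eE_e'\de s\ge(\bar f_e+\sigma)(N-4n-2)\omega.
\]
The left-hand side of \eqref{eq:upper} is therefore at least $(N-4n-2)\omega Y$, where
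\[
Y:=\sum_e(\bar f_e+\sigma)(c_e-2\eps\omega)\quad\text{satisfies}\quad \bar f\cdot c+\sigma\omega-2\eps F\omega\le Y\le F\omega.
\]
Dividing \eqref{eq:upper} by $N\omega$, we obtain
\[
\bar f\cdot c+\sigma\omega-2\eps F\omega-(4n+2)F\omega/N\le\bar f\cdot c+2nr\eps\omega,
\]
which contradicts \eqref{eq:choice}.
\end{proof}

Write $D_\infty:=\lim_{t\to\infty}D(t)$. Lemma~\ref{lem:large} has the following immediate consequence:
\begin{equation}\label{eq:finite}
D_\infty<\infty\quad\Longrightarrow\quad
\sup_{t\ge t_0}\omega(t)\le\max\{\omega_0,D_\infty/\gamma\}\quad\text{and}\quad\omega(t)<\omega_0\ \text{ for all large }t.
\end{equation}
The limit points can now be identified by averaging over long windows, as is done for one pair in \cite{GRV}.

\begin{lemma}\label{lem:conv}
A dynamic equilibrium with $D_\infty<\infty$ is convergent.
\end{lemma}
\begin{proof}
By \eqref{eq:finite}, $\bar\omega:=\sup_t\omega(t)$ is finite. By Lemma~\ref{lem:slow}, for every fixed $S$ the oscillation of $c$ on $[t,t+S]$ tends to zero as $t\to\infty$.

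Suppose that \eqref{eq:conv} fails. Then there are $S_i\to\infty$ and $s_i\ge t_0$ with the following two properties. First, if $\pi^i$ is the average of $\pi$ on $J_i:=[s_i,s_i+S_i]$, then $(\pi^i,c(s_i))$ stays bounded away from $\mc W$. Second, the oscillation of $c$ on $[s_i,s_i+S_i+n\bar\omega]$ tends to zero. Along a subsequence, $(\pi^i,c(s_i))\to(\pi^*,c^*)$, with $\pi^*\in\mc S$.

If $p\in\mc P_k$ and $(A^\top c^*)_p>\delta_k(c^*)$, then for large $i$ the path $p$ is not optimal at any time in $J_i$. So $\pi_p^*=0$.

Every trip lasts at most $n\bar\omega$, so the average of $u_e$ on $J_i$ tends to $(A\pi^*)_e$. Since $z_e$ is bounded, the average of $f_e$ has the same limit. On $J_i$, the function $c_e$ tends uniformly to $c_e^*$. Also $f_e\le\kappa_e(c_e)$, with equality for large $i$ if $c_e^*>\tau_e$. Hence $((A\pi^*)_e,c_e^*)\in\Gamma_e$. So $(\pi^*,c^*)\in\mc W$, a contradiction.
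\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph{Part (i).}
If $D_\infty<\infty$, the equilibrium is convergent by Lemma~\ref{lem:conv}. Suppose that $D_\infty=\infty$. Lemma~\ref{lem:entropy} gives
\begin{equation}\label{eq:Domega}
D(t)\le\alpha+r|\mc E|\,\omega(t)\qquad\text{for all }t\ge t_1,
\end{equation}
so $\omega(t)\to\infty$. Choose $s_0\ge t_1$ such that $\omega\ge\omega_0$ on $[s_0,\infty)$, and put $s_{i+1}:=s_i+N\omega(s_i)$. Then $s_i\to\infty$, and Lemma~\ref{lem:large} gives $D(s_i)\ge(\gamma/N)(s_i-s_0)$. By \eqref{eq:growth}, the ratios $s_{i+1}/s_i$ are bounded. As $D$ is nondecreasing, $\liminf_tD(t)/t>0$. By \eqref{eq:Domega}, the equilibrium is explosive.

The alternatives exclude each other because $\mc W$ is bounded. Indeed, if $(\pi,c)\in\mc W$, then $(A\pi)\cdot c=\sum_kr_k\delta_k(c)\le\bar f\cdot c$. By \eqref{eq:slack}, it follows that $\sigma\sum_{e:\,c_e\ge\bar c}c_e\le\bar c\sum_e\bar f_e$.

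\paragraph{Part (ii).}
Put $\omega_1:=\max\{\omega_0,(\alpha+r|\mc E|\omega_0)/\gamma\}$. Fix a finite $M>n\omega_1$, and take an $M$-equilibrium, which exists by Lemma~\ref{lem:exist}.

Almost every driver who enters a link after time $t_1$ has total travel time at most $M$. By \eqref{eq:load}, $u_e=0$ a.e.\ on the open set $\{t>t_1:\ c_e(t)>M\}$, so $c_e$ cannot increase on this set. Hence the delays are bounded. Since $Q\le rM$, Lemma~\ref{lem:entropy} shows that $D_\infty<\infty$.

This bound depends on $M$, but it can now be improved. By \eqref{eq:finite}, $\omega(t)<\omega_0$ for all large $t$. From some time on, every path thus takes less than $n\omega_0<M$, and nobody opts out. So $Q(t)=0$ for all large $t$, and Lemma~\ref{lem:entropy} gives
\[
D_\infty\le\alpha+r|\mc E|\omega_0.
\]
Applying \eqref{eq:finite} again, we find that $\omega(t)\le\omega_1$ for \emph{all} $t\ge t_0$. Every path therefore takes less than $M$ at every departure time $\theta\ge t_0$, and $q_k=0$ a.e. The $M$-equilibrium is a dynamic equilibrium, and it is convergent by Lemma~\ref{lem:conv}.

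\paragraph{Part (iii).}
For $0\le x<C_e$, the quantity $Z_e^*(x):=\sup_{c\ge\tau_e}\{xc-Z_e(c)\}$ is finite. In case (a), Lemma~\ref{lem:entropy} gives $D_\infty\le\alpha+\sum_eZ_e^*(r)<\infty$, and Lemma~\ref{lem:conv} applies.

In case (b), we use \eqref{eq:identity} with node-dependent times. Fix a large $t$. With a common origin, let $s_v$ be the earliest time at which $v$ can be reached when leaving the origin at time $t$. With a common destination, let $s_v$ be the latest time at which one can leave $v$ and reach the destination by time $t$. In both cases, all $s_v$ tend to infinity with $t$, and
\begin{equation}\label{eq:labels}
\ell_k(s_{o_k})=s_{d_k}\quad\text{for all }k,\qquad s_w-s_v\le c_e(s_v)\quad\text{for every link $e$ from $v$ to $w$}.
\end{equation}
For a common destination, the inequality holds because $E_e(s_v)<s_w$ would allow a later departure from $v$.

Consider the drivers of pair $k$ with $\theta\ge t_0$. Almost every one with $\theta<s_{o_k}$ passes each node $v$ of her path no later than $s_v$, and almost every one with $\theta>s_{o_k}$ passes it no earlier than $s_v$. With a common origin, this follows from the second claim of Lemma~\ref{lem:chain}. With a common destination, it holds because the former drivers do arrive by time $t$, while the latter cannot. By \eqref{eq:load}, almost no driver enters a link $e$ exactly at time $s_{v(e)}$. Thus the former drivers contribute $\log\ell_p'$ to \eqref{eq:identity}, and the latter contribute nothing. By \eqref{eq:arrived}, \eqref{eq:history}, and \eqref{eq:labels},
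\[
\sum_e(z_e+D_e)(s_{v(e)})\le\alpha+\sum_kr_k(s_{d_k}-s_{o_k})\le\alpha+\sum_e\bar f_e\,c_e(s_{v(e)}).
\]
The last step sums the inequality in \eqref{eq:labels} along each path $p$ with weight $\bar\pi_p$. Letting $t\to\infty$ gives $D_\infty\le\alpha+\sum_eZ_e^*(\bar f_e)<\infty$, and Lemma~\ref{lem:conv} completes the proof. \qed

\section{An explosive equilibrium}\label{sec:example}
This section proves Theorem~\ref{thm:explosive}. The network consists of ten blocks. In each block, four pairs use very narrow links and rotate among equally slow routes, with a period that grows geometrically. On their way to the narrow links, they send bursts of traffic across a wide road. The bursts create a moving wave of queues that catches any driver who tries to travel along that road. The wide roads could easily carry all the demand, but the pairs keep them closed to one another.

\subsection{Preliminaries}
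We describe the network with zero free-flow times. This entails no loss of generality, because it will be acyclic and its origins will have no incoming links. Indeed, choose numbers $x_v$ that vanish at the origins and increase strictly along every link, and give a link from $v$ to $w$ the free-flow time $x_w-x_v>0$. Measuring time at node $v$ by $t-x_v$ removes the free-flow times and preserves all comparisons of arrival times.

A point queue with zero free-flow time, capacity $C$, and cumulative inflow $U$ has the exit map
\begin{equation}\label{eq:queue}
E(t)=\max_{0\le y\le t}\Big\{y+\frac{U(t)-U(y)}{C}\Big\}.
\end{equation}
We use two consequences. First, $E=U/C$ if $U(t)\ge Ct$ for all $t$. Second, suppose that a stream with strictly increasing $U$ crosses a series of links that have decreasing capacities and carry no other traffic. Then the exit map of the whole series is \eqref{eq:queue}, with $C$ the last capacity. To see this, label the drivers by their cumulative mass $\xi$. Each link transforms the entry times $a(\xi)$ into the exit times $\max_{\zeta\le\xi}\{a(\zeta)+(\xi-\zeta)/C\}$, and the composition of two such transformations is the one with the smaller capacity.

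Fix $\eps\in(0,1)$ and an integer $L\ge75/\eps$. For an integer $q\ge2$, let $\lambda>1$ solve
\begin{equation}\label{eq:lambda}
\lambda^{2q-1}=1+\lambda+\dots+\lambda^{q-1},
\end{equation}
and put
\[
m:=2q,\qquad\Lambda:=\lambda^m,\qquad \nu_i:=\frac{\lambda-1}{\lambda^{2^i}-1}\quad(0\le i\le L).
\]
Equation \eqref{eq:lambda} implies $\Lambda\ge q$ and $\lambda^q\le q$. So $\lambda\to1$, $\Lambda\to\infty$, and $\nu_i\to2^{-i}$ as $q\to\infty$. We fix $q$ so large that
\begin{equation}\label{eq:param}
m\ge5\cdot2^L,\qquad\Lambda\nu_L>\lambda,\qquad 2^{i-1}\nu_i\ge1/3\quad(1\le i\le L).
\end{equation}

For $j\in\Z$, call the intervals $[\lambda^j\Lambda^l,\lambda^{j+1}\Lambda^l)$, $l\in\Z$, the \emph{phases} of $j$. Let $H_j(t)$ be the measure of the part of $[0,t]$ that they cover, and put
\[
\bar H_j(t):=t-H_j(t),\qquad G_j:=\Lambda H_j+\bar H_j.
\]
Then $t\le G_j(t)\le\Lambda t$. Each of $H_j$, $\bar H_j$, $G_j$, and $G_j^{-1}$ commutes with multiplication by $\Lambda$. From $H_j(\lambda^j)=\lambda^j(\lambda-1)/(\Lambda-1)$ and \eqref{eq:lambda}, we get
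\begin{equation}\label{eq:G}
G_j(\lambda^j)=\lambda^{j+1},\qquad G_j(\lambda^{j+1})=\lambda^{j+1}+\Lambda(\lambda-1)\lambda^j=\lambda^{j+q+1}.
\end{equation}
Hence the derivative of $\bar H_j\circ G_j^{-1}$ is the indicator of $\bigcup_l[\lambda^{j+q+1}\Lambda^l,\lambda^{j+2q+1}\Lambda^l)$. For every set $\mc J$ of $m$ consecutive integers, it follows that
\begin{equation}\label{eq:sums}
\sum_{j\in\mc J}H_j(t)=t,\qquad\sum_{j\in\mc J}\bar H_j(G_j^{-1}(t))=qt.
\end{equation}

\subsection{One block}
A block is specified by an integer $j_0$. Let $\mc J:=\{j_0,\dots,j_0+m-1\}$. The block has an entrance node, an exit node, and four pairs, each with its own origin and destination. For every $j\in\mc J$, it has the following links, all with distinct end nodes:
\begin{itemize}
\item \emph{wide} links $g_{j,1},\dots,g_{j,L}$, where $g_{j,i}$ has capacity $\nu_i$;
\item \emph{narrow} links $e_j^1$, of capacity $\Lambda^{-2}$, and $e_j^2,e_j^3,e_j^4$, of capacity $\Lambda^{-3}$.
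\end{itemize}
They are joined by \emph{connectors}, which are links of capacity $25/\eps$. No queue will form on a connector.

The following table lists route $j$ of each pair, the cumulative departures that we assign to it, and the resulting demand. The demands are constant by \eqref{eq:sums}, and their sum is at most $5$.
\[
\begin{array}{c|l|l|c}
\text{pair}&\text{route }j&\text{departures up to time }\theta&\text{demand}\\\hline
1&g_{j,1},\dots,g_{j,L},\ e_j^1,\ e_j^2&H_j(\theta)&1\\[2pt]
2&e_j^2,\ e_j^3&\Lambda^{-1}\bar H_j(G_j^{-1}(\theta))&q/\Lambda\\[2pt]
3&e_j^3,\ e_j^4&\Lambda^{-2}H_j(\theta)&\Lambda^{-2}\\[2pt]
4&g_{j,1},\dots,g_{j,L},\ e_j^1,\ e_j^4&\Lambda^{-1}\bar H_j(\theta)&(m-1)/\Lambda
\end{array}
\]
Connectors lead from each origin to the first link of each of its routes, from each link of a route to the next, and from the last link to the destination.

There are also \emph{lateral} connectors, to which we assign no traffic. One leads from the head of $g_{j,i}$ to the tail of $g_{j+2^{i-1},i}$ if $j+2^{i-1}\in\mc J$, and to the exit otherwise. One leads from the entrance to the tail of $g_{j,i}$ whenever $j-2^{i-1}\notin\mc J$. For each $i$, the links $g_{j,i}$ thus form $2^{i-1}$ disjoint lanes from the entrance to the exit. By \eqref{eq:param}, the lanes of a block have total capacity at least $L/3$.

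\begin{lemma}\label{lem:block}
For every $j\in\mc J$ and $\theta\ge0$, departure at time $\theta$ along route $j$ leads to arrival at time $\Lambda^3\theta$, $\Lambda^2\theta$, $\Lambda\theta$, and $\Lambda^2\theta$ for pairs $1$, $2$, $3$, and $4$, respectively. The delay on $e_j^2$ at time $t$ is at least $(\Lambda-1)t$.
\end{lemma}
\begin{proof}
We omit the index $j$. Pairs 1 and 4 together feed the series $g_1,\dots,g_L,e^1$, whose capacities decrease, with the cumulative inflow $H+\bar H/\Lambda=G/\Lambda$. Here and at the three links below, the bounds $t\le G(t)\le\Lambda t$ show that $U(t)\ge Ct$, so that $E=U/C$. In particular, departure at time $\theta$ leads to exit from $e^1$ at time $\Lambda G(\theta)$.

By time $\Lambda G(\theta)$, link $e^2$ has received the mass $H(\theta)$ from pair 1 and $\bar H(\theta)$ from pair 2. So its cumulative inflow is $G^{-1}/\Lambda$, and its exit map is $\Lambda^2G^{-1}$.

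By time $t$, link $e^3$ has received $\Lambda^{-3}\bar H(t)$ from pair 2 and $\Lambda^{-2}H(t)$ from pair 3. So its cumulative inflow is $\Lambda^{-3}G$, and its exit map is $G$.

By time $G(\theta)$, link $e^4$ has received $\Lambda^{-2}H(\theta)$ from pair 3 and $\Lambda^{-2}\bar H(\theta)$ from pair 4. So its cumulative inflow is $\Lambda^{-2}G^{-1}$, and its exit map is $\Lambda G^{-1}$.

Composing these maps gives the four arrival times. The last claim follows from $\Lambda^2G^{-1}(t)\ge\Lambda t$.
\end{proof}

The next lemma shows that the lateral connectors are of no use, either as shortcuts or as a way across the block.

\begin{lemma}\label{lem:wave}
Under the assigned departures, the following hold.
\begin{itemize}
\item[(a)] From the origin of pair $1$ or $4$, no path within the block reaches the head of $g_{j,L}$ earlier than route $j$ does.
\item[(b)] For every $l\in\Z$, a driver who is at the entrance at a time $t\ge\lambda^{j_0+2^L}\Lambda^l$ cannot reach the exit before time $\lambda^{j_0}\Lambda^{l+1}$.
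\end{itemize}
\end{lemma}
\begin{proof}
Departure at time $\theta$ along route $j$ leads to exit from $g_{j,i}$ at time
\[
X_{j,i}(\theta)=\max_{0\le y\le\theta}\Big\{y+\frac{G_j(\theta)-G_j(y)}{\Lambda\nu_i}\Big\}.
\]
For $i=0$, this formula gives $X_{j,0}(\theta)=\theta$. All these maps commute with multiplication by $\Lambda$.

The function $y-G_j(y)/(\Lambda\nu_i)$ is nonincreasing during the phases of $j$ and increasing between them. By \eqref{eq:G}, at the start $y$ of a phase it equals $y(1-\lambda/(\Lambda\nu_i))$, and by \eqref{eq:param} these values increase with $y$. Consequently,
\begin{equation}\label{eq:X}
X_{j,i}(\theta)=\max\Big\{\theta,\ \lambda^j+\frac{G_j(\theta)-G_j(\lambda^j)}{\Lambda\nu_i}\Big\}\qquad\text{for }\lambda^j\le\theta\le\lambda^j\Lambda.
\end{equation}
Since $1+(\lambda-1)/\nu_i=\lambda^{2^i}$, we obtain in particular
\begin{equation}\label{eq:last}
X_{j,i}(\lambda^{j+1}\Lambda^l)=\lambda^{j+2^i}\Lambda^l.
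\end{equation}

(a) Let $1\le i\le L$, $s:=2^{i-1}$, and $\lambda^j\le\theta\le\lambda^j\Lambda$. By the definition of the maps $G_j$,
\begin{align*}
G_j(\theta)-G_j(\lambda^j)&\le\Lambda(\lambda-1)\lambda^j+\theta-\lambda^j,\\
G_{j-s}(\theta)-G_{j-s}(\lambda^{j-s})&\ge\Lambda(\lambda-1)\lambda^{j-s}+\theta-\lambda^j.
\end{align*}
Insert the first bound in \eqref{eq:X}. Use the second with $y=\lambda^{j-s}$ in the definition of $X_{j-s,i}$. As $\nu_i\le\nu_{i-1}$, we get
\[
X_{j,i-1}(\theta)\le\max\Big\{\theta,\ \lambda^{j+s}+\frac{\theta-\lambda^j}{\Lambda\nu_i}\Big\}\le X_{j-s,i}(\theta).
\]
By scaling, $X_{j,i-1}\le X_{j-s,i}$ for all departure times. So the lateral connector into $g_{j,i}$ never gives an earlier arrival than route $j$. By induction in topological order, $X_{j,i}(\theta)$ is the earliest arrival time at the head of $g_{j,i}$.

(b) Assign to $g_{j,i}$ the threshold $\lambda^{j+2^{i-1}}\Lambda^l$. By \eqref{eq:last} for $i-1$ and $i$, entering $g_{j,i}$ at its threshold leads to exit at time $\lambda^{j+2^i}\Lambda^l$. This exit time is the threshold of both wide links that can follow, namely $g_{j,i+1}$ and $g_{j+2^{i-1},i}$. By FIFO, a driver who enters one wide link at or after its threshold does so at every subsequent one.

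A path from the entrance to the exit contains no narrow link. Its first wide link has $j+2^{i-1}<j_0+2^L$, so the driver enters it after its threshold. Its last wide link has $j+2^{i-1}\ge j_0+m$, so she leaves it no earlier than $\lambda^{j_0+m}\Lambda^l$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:explosive}}
A \emph{corridor} consists of five blocks, with $j_0=-2^Lh$ for $h=1,\dots,5$. A connector joins the exit of each of the first four blocks to the entrance of the next. Suppose that a driver enters the first block at a time $\theta\in[\Lambda^l,\Lambda^{l+1})$. By Lemma~\ref{lem:wave}(b) and induction, she cannot leave block $h$ before time $\lambda^{-2^Lh}\Lambda^{l+h}$. By \eqref{eq:param}, she cannot leave the corridor before time
\begin{equation}\label{eq:corridor}
\lambda^{-5\cdot2^L}\Lambda^{l+5}\ge\Lambda^{l+4}>\Lambda^3\theta.
\end{equation}

The network consists of two disjoint corridors, and thus has $40$ pairs. For each pair, add a connector from its origin to the entrance of the \emph{other} corridor, and one from the exit of that corridor to its destination. Origins have no incoming links and destinations have no outgoing links, so the network is acyclic.

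The pairs of one corridor have total demand at most $25\le\eps L/3$. Send this demand through the other corridor, splitting it in each block among the lanes in proportion to their capacities. This defines $\bar\pi\in\mc S$ with $(A\bar\pi)_e\le\eps C_e$ for all $e$.

Now let all pairs depart as in the table. A path of a given pair either crosses the whole other corridor or stays in the pair's own block. By \eqref{eq:corridor} and Lemma~\ref{lem:block}, paths of the first kind are slower than the assigned routes for every $\theta>0$. A path of the second kind can differ from an assigned route in only two ways. It may use lateral connectors, which gains nothing by Lemma~\ref{lem:wave}(a). For pair 4, it may also insert $e_j^2,e_j^3$ between $e_j^1$ and $e_j^4$, which gains nothing by FIFO. Finally, all assigned routes of a pair have the same arrival time by Lemma~\ref{lem:block}. So the departures form a dynamic equilibrium, and the last claim of that lemma shows that it is explosive. \qed

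\begin{remark}
In this network, the constant path inflow $\bar\pi$ creates no queues and is also a dynamic equilibrium. The same empty network can thus stay in free flow forever or become congested without bound, depending only on what the drivers expect of one another.
\end{remark}

\section{Conclusion}\label{sec:conclusion}
We have studied dynamic equilibria in transportation networks with arbitrary topology and any number of origin-destination pairs. When the demand is strictly within capacity, every equilibrium whose delays do not grow linearly converges to the set of Wardrop equilibria, and such an equilibrium exists from every initial state. Linear growth is impossible when link capacities exceed the total demand, and also with a common origin or destination. In general it can occur at arbitrarily light load, so the boundedness theorem for single-commodity networks does not extend to multiple commodities.

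Several questions remain. When the Wardrop delay vector is not unique, as can happen with point queues, we have proved convergence to the set of such vectors but not to one of them. We have not treated demands exactly at capacity, or links with spillback. Our results concern drivers who anticipate their travel times, and do not settle the multi-pair version of the adaptive dynamics of \cite{CSADF}. Finally, it would be useful to know how few pairs suffice for an explosive equilibrium, and which tolls or information policies rule such equilibria out.

\end{document}
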